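\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{lmm}{Lemma}[section]
\newtheorem{prp}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Et}{\widehat{E}}
\newcommand{\Wt}{\widehat{W}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\HB}{\mathrm{HB}}
\newcommand{\QC}{\mathrm{QC}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}

\title{Nahm transform and the classification of\\ quantum holomorphic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\begin{abstract}
We prove that solutions of Hitchin's equations on the Riemann sphere, of any rank and with
arbitrary irregular singularities, are equivalent to pairs of Hilbert space operators satisfying
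$[X_1,X_2]=0$ and $[X_1^*,X_1]+[X_2^*,X_2]=1$, up to explicit summands called vertical lines.
Apart from self-adjointness and non-degeneracy, the only condition on the pair is a bound on the
number of eigenvalues of $X_1^*X_1+X_2^*X_2$. We show that this bound forces the joint spectrum to
be an algebraic curve, whose degree can be read from the eigenvalues. Under the equivalence, Nahm
transform is the substitution $(X_1,X_2)\mapsto(X_2,-X_1)$. In particular, it is one element of
an action of $\mathrm{U}(2)$.
\end{abstract}

\section*{Introduction}

Nahm transform takes a harmonic bundle on the punctured complex line, that is, a solution of
Hitchin's equations \cite{hit}, to a harmonic bundle on the dual line. Szab\'o constructed it for
logarithmic poles at finite distance and a pole of Poincar\'e rank $1$ at infinity \cite{sz1},
and identified it with the parabolic minimal Laplace transform of $\mathcal D$-modules
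\cite{sz2}. He then showed that it is a hyper-K\"ahler isometry \cite{sz3} and weakened the
assumptions on the residues \cite{sz4}. Sabbah \cite{sab} treats the transform by means of
twistor $\mathcal D$-modules.

Laplace transform only renames the two generators of the Weyl algebra. The changes of rank and of
singularities that it causes come from looking at one module in two ways. Harmonic metrics, on the
other hand, are defined only after one generator has been chosen as the coordinate. One may
therefore ask for a description of a harmonic bundle, \emph{metric included}, that involves no such
choice and in which Nahm transform is a renaming too.

We find such a description in the equations
\begin{equation}\label{eq:main}
   [X_1,X_2]=0,\qquad [X_1^*,X_1]+[X_2^*,X_2]=1 .
\end{equation}
Cornalba and Taylor \cite{ct} introduced them to quantize holomorphic curves, and solved them
perturbatively. Arnlind, Hoppe and Kontsevich (\cite{ahk}, Section 6.4) ask for their solutions
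attached to algebraic curves. Bhattacharya and Kontsevich \cite{bk} view them as a case of
Nekrasov's equation, for which the condition at infinity remains to be specified. Exact solutions
are known for special curves, such as the hyperbola \cite{ahk} and the parabola \cite{cdhm,hop}.
Felder and Hoppe \cite{fh} give a conjectural solution for $X_2=X_1^d$ in terms of Gaussian
integrals.

Our main result (Theorem \ref{thm:main}) classifies the solutions of (\ref{eq:main}) that satisfy
the operator version of quadratic area growth. They are all algebraic, and apart from vertical
lines they correspond exactly to wild harmonic bundles. The equations are visibly invariant under
$\mathrm{U}(2)$, and the quarter turn is Nahm transform.

Let us comment on the assumptions and the methods. The harmonic bundles may have any number of
poles, of any order, ramified or not, and no semi-simplicity or resonance condition is imposed.
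On the operator side no asymptotic model is prescribed: the rank, the poles and the parabolic
weights are all determined by $X_1$ and $X_2$. The correspondence is itself a Nahm transform, whose
spectral parameter is a creation operator. Its algebra is that of the reciprocity of Corrigan and
Goddard \cite{cg} and of Braam and van Baal \cite{bvb}; non-commuting parameters were brought into
this algebra by Nekrasov and Schwarz \cite{ns}. The use of Dirac zero modes to attach a subset of
Euclidean space to matrices is taken from matrix theory, see \cite{bd}. To prove algebraicity we
use a determinant in the spirit of Quillen \cite{qui}.

\section{Wild harmonic bundles and Nahm transform}\label{sec:nahm}

Let $S\subset\C$ be finite and $U=\C\setminus S$, with coordinate $x$ and the Euclidean metric.
A \emph{harmonic bundle} on $U$ is a Hermitian bundle $E$ of finite rank $r$, with a unitary
connection $\nabla$ and an endomorphism $\theta$ such that
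$$
   [\nabla_{\bar x},\theta]=0,\qquad [\nabla_x,\nabla_{\bar x}]+[\theta,\theta^*]=0 .
$$
The Higgs field is $\theta\,dx$. The bundle is \emph{wild} if the coefficients of
$\det(\xi-\theta(x))$ are rational in $x$; this includes the tame case. A morphism is a parallel
map commuting with $\theta$ and $\theta^*$, defined outside a finite set. We denote by $\HB$ the
category of wild harmonic bundles, with $r$ and $S$ arbitrary.

\begin{thm}[T. Mochizuki \cite{moc}, Sections 5.1, 7.2, 7.4, 8.4]\label{thm:moc}
Let $E\neq0$ be a wild harmonic bundle.
\begin{enumerate}
\item Its curvature is bounded for the Poincar\'e metric near each puncture. Thus
$|[\theta,\theta^*]|=O((\rho\log\rho)^{-2})$, where $\rho=|x-p|$ near $p\in S$ and $\rho=|x|$
near infinity.
\item The holomorphic sections of polynomial growth extend $E$ to a meromorphic bundle on the
sphere. In particular $E$ has a non-zero holomorphic section which is bounded near $S$ and grows
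polynomially at infinity.
\item The space of $L^2$ harmonic $1$-forms with values in $E$ is finite-dimensional.
\end{enumerate}
\end{thm}

We use the first statement together with Henrici's inequality \cite{hen}: a matrix $\theta$ is
within $C_r|[\theta,\theta^*]|^{1/2}$ of a normal matrix with the same eigenvalues. Hence $|\theta|$
grows at most polynomially at the punctures, and at infinity $\theta$ is normal up to $o(1)$.

\begin{lmm}\label{lem:liou}
A bounded holomorphic map $s$ between harmonic bundles on $U$ that commutes with $\theta$ is a
morphism.
\end{lmm}
\begin{proof}
We have $\partial_x\partial_{\bar x}|s|^2=|\nabla_xs|^2+|[\theta^*,s]|^2$, and a bounded
subharmonic function on $U$ is constant.
\end{proof}

\subsection{Pairs of operators}

Scalar products are linear in the first variable. A \emph{pair} $Z$ on a Hilbert space $K$
consists of operators $Z_1,Z_2$ and formal adjoints $Z_1^*,Z_2^*$, defined on a dense subspace
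$\Q$ which is complete for the joint graph norm. Put
$$
   Av=(Z_1v,Z_2v),\qquad Bv=(-Z_2^*v,Z_1^*v).
$$
The pair has \emph{charge} $c$ if
$$
   A\Q\perp B\Q,\qquad \|Av\|^2=\|Bv\|^2+c\|v\|^2 .
$$
This is the weak form of $[Z_1,Z_2]=0$, $\sum[Z_i^*,Z_i]=c$. It is preserved by the translations
$Z\mapsto Z-z$, $z\in\C^2$, and by $\mathrm{U}(2)$. An element of $K^2$ is \emph{exact} if it is
in $A\Q$, \emph{coexact} if it is in $B\Q$, \emph{closed} if it is orthogonal to $B\Q$, and
\emph{coclosed} if it is orthogonal to $A\Q$. It is \emph{harmonic} if it is closed and coclosed.
We raise indices by $\psi^1=\psi_2$, $\psi^2=-\psi_1$. For differential operators, $\Q$ will be
the closure of the smooth sections with compact support in $U$. Points have capacity zero, so it
does not change if $S$ is enlarged.

A pair of charge $0$ \emph{has a gap} if $A$ is bounded below. Then
$G=(A^*A)^{-1}=(B^*B)^{-1}$ is bounded, and the projection to the harmonic space is
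$$
   \Pi=1-AGA^*-BGB^* .
$$

The following situation will occur three times. We have a pair $Z$ of charge $0$ with a gap,
possibly depending on a complex parameter through a translation. We also have operators
$W_1,W_2$ with
\begin{equation}\label{eq:ZW}
 [W_1,W_2]=0,\quad \sum[W_i^*,W_i]=c,\quad [Z_i,W_j]=0,\quad [Z_i,W_j^*]=\delta_{ij}.
\end{equation}
Each $W_j$ is of one of two kinds. Either it is a $\bar\partial$-operator in the parameter, or
its real and imaginary parts generate unitary groups on $K$ that conjugate $Z$ into its translates.
We call an element \emph{smooth} if all words in the $W_j,W_j^*$ can be applied to it. The
operators $G:K\to\Q$ and $\Pi$ of $Z-z$ are real-analytic in norm near $z=0$. Therefore they
preserve smooth elements, and their iterated commutators with the $W_j,W_j^*$ are bounded,
locally uniformly in the parameter.

On smooth harmonic elements define
$$
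  \Wt_j=\Pi W_j,\quad \Wt_j^*=\Pi W_j^*,\quad \iota_j\psi=\psi_j,\quad \phi_j\psi=G\psi_j .
$$
For a map $m$ such as $\iota_j$ or $\phi_j$, set $\delta_jm=m\Wt_j-W_jm$ and
$\delta_j^*m=m\Wt_j^*-W_j^*m$.

\begin{lmm}\label{lem:adhm}
For $\psi$ smooth and harmonic,
\begin{equation}\label{eq:second}
   W_j\psi=\Wt_j\psi-AG\psi_j,\qquad W_j^*\psi=\Wt_j^*\psi+BG\psi^j .
\end{equation}
The operators $\Wt$ satisfy the equations of charge $c$. Moreover,
\begin{gather}
   \textstyle\sum Z_i\iota^i=0,\qquad \sum Z_i^*\iota_i=0, \label{eq:S0}\\
   \delta_j\iota_i=Z_i\phi_j,\qquad \delta_j^*\iota^i=-Z_i^*\phi^j, \label{eq:S1}\\
   \textstyle\sum\delta_j\phi^j=0,\qquad \sum\delta_j^*\phi_j=0. \label{eq:S2}
\end{gather}
\end{lmm}
\begin{proof}
By (\ref{eq:ZW}) we have $A^*W_j\psi=-\psi_j$, $B^*W_j\psi=0$, $A^*W_j^*\psi=0$ and
$B^*W_j^*\psi=\psi^j$. This gives (\ref{eq:second}). As exact and coexact elements are orthogonal,
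$\ip{\Wt_i\psi}{\Wt_j^*\psi'}=\ip{W_i\psi}{W_j^*\psi'}$. Passing from $W$ to $\Wt$ lowers both
$\sum\|W_j\psi\|^2$ and $\sum\|W_j^*\psi\|^2$ by $\sum\ip{G\psi_j}{\psi_j}$. So the charge is $c$.

Equation (\ref{eq:S0}) is harmonicity, and (\ref{eq:S1}) restates (\ref{eq:second}). Finally,
expand $[W_1,W_2]\psi=0$ and $[W_1^*,W_2^*]\psi=0$ using (\ref{eq:second}) twice. Since $A$ and $B$
are injective, the exact part of the first identity and the coexact part of the second give
(\ref{eq:S2}).
\end{proof}

\subsection{Nahm transform}\label{ssec:nahm}

Let $E$ be wild. Let $\widehat U$ be the set of $\xi\in\C$ which are not limits of eigenvalues of
$\theta(x)$ as $x\to\infty$; its complement is finite. On $L^2(U,E)$ take
$$
    Z=(\nabla_{\bar x},\ \theta-\xi),\qquad W=(x,\ -\partial_{\bar\xi}).
$$
Hitchin's equations say that $Z$ has charge $0$. For $f\in\Q$, Kato's inequality gives
$|f|\in H^1(\C)\subset L^4$. Together with Rellich's lemma on compact subsets of $U$, this shows
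that $\Q\to L^2(\Omega,E)$ is compact for every disk $\Omega$. For $\xi\in\widehat U$, the inverse
of $\theta-\xi$ is bounded near infinity. Hence $0$ is not in the essential spectrum of $A^*A$.
An element of the kernel is parallel and $L^2$, so it is zero. Thus $Z$ has a gap.

The harmonic elements are the $L^2$ harmonic forms $\alpha_1d\bar x+\alpha_2dx$ of
$(E,\theta-\xi)$. By Theorem \ref{thm:moc} they form a bundle $\Et$ of finite rank on
$\widehat U$. By Lemma \ref{lem:adhm} it is a harmonic bundle for the $L^2$ metric, the projected
connection and $\widehat\theta=-\Pi x$. This is the \emph{Nahm transform} of $E$. For the
singularities considered in \cite{sz1,sz2} it is the transform defined there, up to the
normalization of $\xi$.

\section{Quantum curves}\label{sec:qc}

For a pair $X$ and $z=(x,\xi)\in\C^2$, let $A_z,B_z$ be the operators of $X-z$. The \emph{Dirac
operator} is $D_z(v,w)=A_zv+B_zw$.

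\begin{dfn}
A \emph{quantum curve} is a Hilbert space $H$ with a pair $X$ of charge $1$ such that:
\begin{enumerate}
\item $\Q$ is maximal, i.e.\ it is the intersection of the domains of the Hilbert space adjoints
of $X_1,X_2,X_1^*,X_2^*$;
\item the inclusion $\Q\to H$ is compact;
\item $D_z:\Q^2\to H^2$ is bijective for at least one $z$.
\end{enumerate}
Its \emph{spectrum} $\Sigma$ is the set of $z$ for which $D_z$ is not bijective.
\end{dfn}

The first condition expresses self-adjointness and the second one properness. The third says that
the spectrum is not all of $\C^2$.

Write $X_1=T_1+iT_2$ and $X_2=T_3+iT_4$ with $T_\alpha$ symmetric. Let $R$ be the self-adjoint
operator of the form $\sum\|T_\alpha v\|^2$, so that $R=X_1^*X_1+X_2^*X_2-\frac12$. Let
$\frac12\leq\lambda_1\leq\lambda_2\leq\cdots$ be its eigenvalues.

\begin{dfn}
A quantum curve has \emph{finite density} if $\#\{k:\lambda_k\leq t\}=O(t)$.
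\end{dfn}

In the classical limit this number is the area of the curve inside the ball of radius $\sqrt t$,
divided by $\pi$. We denote by $\QC$ the category of quantum curves of finite density.

A morphism is a bounded operator that respects the domains and commutes with the $X_i,X_i^*$. By
maximality its adjoint is a morphism too. It follows that morphisms are exactly the operators
intertwining the bounded operators $R^{-1/2}$ and $T_\alpha R^{-1/2}$. Hence they have polar
decompositions, and their kernels and the closures of their images are orthogonal summands.

The group $\mathrm{U}(2)$ acts on quantum curves without changing $R$. We write $H^\sharp$ for
$H$ with the pair $(X_2,-X_1)$.

Let $\mu_1(z)\leq\mu_2(z)\leq\cdots$ be the eigenvalues of $B_z^*B_z$, and put $\mu=\mu_1$. Thus
$\mu_k(0)=\lambda_k-\frac12$. By the min-max principle,
\begin{equation}\label{eq:lip}
   \big|\mu_k(z)^{1/2}-\mu_k(z')^{1/2}\big|\leq|z-z'| .
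\end{equation}

\begin{lmm}\label{lem:div}
We have $\Sigma=\{\mu=0\}$. Near a point $z_1$ with $\dim\ker B_{z_1}=n$ there is a holomorphic
function $f\not\equiv0$ such that $\mu_1\cdots\mu_n$ lies between two positive multiples of $|f|^2$.
These functions make $\Sigma$ a divisor.
\end{lmm}
\begin{proof}
The differences $D_z-D_{z'}$ are compact, so every $D_z$ is Fredholm of index $0$. As $A_z$ is
bounded below, $\ker D_z=\ker B_z$. Let $\varpi$ be the projection to $(A_{z_1}\Q)^\perp$. For $z$
near $z_1$ it is uniformly bounded below on $(A_z\Q)^\perp\supset B_z\Q$. The family $\varpi B_z$
is antiholomorphic and Fredholm of index $0$. Up to invertible antiholomorphic factors it is
therefore $1\oplus b(z)$, with $b$ an $n\times n$ matrix. By min-max, $f=\overline{\det b}$ has the
required property. So $\Sigma$ is an analytic subset of $\C^2$. It is a proper subset, whence
$f\not\equiv0$.
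\end{proof}

Let $F$ be the Fock space, with $[a,a^*]=1$, $af_0=0$ and orthonormal basis
$f_n=(a^*)^nf_0/\sqrt{n!}$. Put
$$
   V_\xi=\exp(\bar\xi a^*-\xi a),\qquad e_\xi=V_\xi f_0,\qquad \ev_\xi v=\ip{v}{e_\xi}.
$$
Then $V_\xi^*a^*V_\xi=a^*+\xi$ and $\ev_\xi a^*=\xi\ev_\xi$, and $e^{|\xi|^2/2}\ev_\xi$ is
holomorphic in $\xi$. Moreover, $\int_\C|\ip{V_\xi v}{w}|^2=\pi\|v\|^2\|w\|^2$.

The \emph{vertical line} $L_p$ is the space $F$ with $X=(p,a^*)$. It is a quantum curve of finite
density, with $\mu_k(z)=k-1+|x-p|^2$. Its spectrum is the reduced line $x=p$.

\section{Fock transform}\label{sec:fock}

\subsection{From harmonic bundles to quantum curves}

Let $E$ be a wild harmonic bundle. On $L^2(U,E\otimes F)$ take
$$
   Z=\Big(\nabla_{\bar x}+\frac x2,\ \theta-a^*\Big),\qquad W=(x,\ a^*).
$$
Test sections are required to lie in the domain of all powers of $a^*a$. The term $x/2$
contributes $-1$ to the charge of $Z$ and the term $a^*$ contributes $+1$, so this charge is $0$.
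Relations (\ref{eq:ZW}) hold with $c=1$.

\begin{lmm}\label{lem:gap}
This pair has a gap.
\end{lmm}
\begin{proof}
Since $2\|Af\|^2\geq\|Z_2f\|^2+\|Z_2^*f\|^2$, it suffices to work in one fiber. Let
$f\in E_x\otimes F$ be a unit vector and $\varepsilon=\|Z_2f\|+\|Z_2^*f\|$. Let $\sigma$ be the
partial trace over $E_x$ of the projection to $f$. It has trace $1$ and rank at most $r$, so
$\Tr\sigma^2\geq1/r$.

The unitary $\exp(\xi Z_2^*-\bar\xi Z_2)$ is the tensor product of a unitary of $E_x$ with $V_\xi$,
and it moves $f$ by at most $|\xi|\varepsilon$. Hence
$\Tr(\sigma V_\xi\sigma V_\xi^*)\geq1/r-2|\xi|\varepsilon$. The left side is non-negative and has
integral $\pi$ over $\C$. Integrating over $|\xi|\leq1/(4r\varepsilon)$ gives
$\varepsilon^2\geq1/(32r^3)$.
\end{proof}

\begin{dfn}
The \emph{Fock transform} $\Phi(E)$ is the harmonic space of $Z$, with the operators $X_j=\Wt_j$
on the domain $\Q=\{\psi:x\psi,\ a\psi\in L^2\}$.
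\end{dfn}

\subsection{From quantum curves to harmonic bundles}

Let $H$ be a quantum curve, and let $K'$ be the space of Hilbert--Schmidt operators $u:F\to H$.
With $x$ as parameter, take
$$
   Z'u=\big((x-X_1)u,\ ua^*-X_2u\big),\qquad
   W'u=\Big(\big(\partial_{\bar x}-\frac x2\big)u,\ ua^*\Big).
$$
All objects attached to these operators will carry a prime. The domain $\Q'$ is the closure of the
finite sums of operators $\ip{\cdot}{f_n}h$ with $h\in\Q$. The pair $Z'$ has charge $0$, and
(\ref{eq:ZW}) holds with $c=0$. For a cut-off function $\chi$ we have
$\|[a,\chi(a^*a/n)]\|=O(n^{-1/2})$. Approximating $u\in K'$ by $u\chi(a^*a/n)$, we get
\begin{equation}\label{eq:dom}
   u\in\Q'\quad\text{if all $uf_n$ are in $\Q$ and $B'u\in K'^2$.}
\end{equation}

We also view $u$ as the entire function $u(\zeta)=\sum\zeta^nuf_n/\sqrt{n!}$. Then $ua$ is
$\zeta u(\zeta)$, and
\begin{equation}\label{eq:barg}
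   \|u\|^2=\frac1\pi\int_\C\|u(\zeta)\|^2e^{-|\zeta|^2},\qquad
   (B'u)(\zeta)=-B_{(x,\bar\zeta)}u(\zeta).
\end{equation}

\begin{dfn}
A point $x_0\in\C$ is \emph{regular} for $H$ if $\mu(x,\xi)$ has a positive lower bound for $x$
near $x_0$ and $|\xi|$ large.
\end{dfn}

At a regular point $Z'$ has a gap. This follows from (\ref{eq:barg}), because the means of
$\|u(\zeta)\|^2$ over circles increase with the radius. We let $\Psi(H)$ be the bundle of harmonic
spaces of $Z'$ over the regular points, with $\nabla_{\bar x}=\Wt_1'$, $\nabla_x=-\Wt_1'^*$ and
$\theta=\Wt_2'$. It satisfies Hitchin's equations by Lemma \ref{lem:adhm}.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item Let $H$ be a quantum curve of finite density. Its spectrum is the divisor of a polynomial
$P_H$, the operator $P_H(X_1,X_2)$ vanishes on a dense invariant subspace, and
$$
    \sum_{\lambda_k\leq t}\frac1{\lambda_k}=\deg P_H\cdot\log t+O(1).
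$$
All but finitely many points are regular, and $\Psi(H)$ is a wild harmonic bundle. Its
characteristic polynomial is $P_H(x,\xi)$ divided by its leading coefficient in $\xi$.
\item The functors $\Phi$ and $\Psi$ are quasi-inverse equivalences between $\HB$ and the full
subcategory of $\QC$ of objects with no summand $L_p$. Every object $H$ of $\QC$ has a unitary
decomposition
$$
    H\cong\Phi(\Psi(H))\oplus L_{p_1}\oplus\cdots\oplus L_{p_m}.
$$
\item The following diagram commutes up to unitary isomorphism.
$$
\xymatrix@C+2cm{
 \HB\ar[r]^{\mathrm{Nahm}}\ar[d]_{\Phi} & \HB\\
 \QC\ar[r]^{(X_1,X_2)\mapsto(X_2,-X_1)} & \QC\ar[u]_{\Psi}}
$$
\end{enumerate}
\end{thm}

In particular, $\mathrm{U}(2)$ acts on the set formed by the isomorphism classes of irreducible
wild harmonic bundles and by the points $p\in\C$. Nahm transform is one element of this group.

\begin{rem}
Wild harmonic bundles correspond to polystable good filtered Higgs bundles of degree $0$
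\cite{bb,moc2}. So the theorem classifies quantum curves of finite density by algebraic data.
\end{rem}

\begin{rem}
By (\ref{eq:main}), the operators $y=X_1-X_2^*$ and $\partial=X_2+X_1^*$ satisfy
$[\partial,y]=1$. The quarter turn replaces $(y,\partial)$ by $(\partial,-y)$, which is the Laplace
substitution. The lines $L_p$ play the role of the $\mathcal D$-modules supported at a point.
\end{rem}

\section{Outline of the proof}

The main idea is to work first in generic unitary coordinates, where the harmonic bundle has no
pole at finite distance. There we obtain the following estimate, which does not depend on the
coordinates.

\begin{dfn}
A quantum curve is \emph{localized} along an algebraic curve $\Gamma$ if for every $\delta>0$
there is $c>0$ such that $\mu(z)\geq c\dist(z,\Gamma)^2$ whenever $\dist(z,\Gamma)\geq\delta$.
\end{dfn}

If this holds for $\Gamma=\{P=0\}$, then $\Sigma\subset\Gamma$ is algebraic. Moreover, every $x$
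at which the leading coefficient of $P$ in $\xi$ does not vanish is regular. We say that $P$ is
\emph{in general position} if its degree in $\xi$ equals its total degree. Then
$|\xi|\leq C(1+|x|)$ on $\Gamma$. This can always be achieved by a rotation.

\begin{prp}\label{prop:1}
If $H$ has finite density, then $\Sigma$ is the divisor of a polynomial $P_H$. If $P_H$ is in
general position, every point is regular. If $H$ is localized along $\Sigma$, then
$\sum_{\lambda_k\leq t}\lambda_k^{-1}=\deg P_H\cdot\log t+O(1)$.
\end{prp}

\begin{prp}\label{prop:2}
Let $E$ be wild and $P=\prod_{p\in S}(x-p)^N\det(\theta-\xi)$, with $N$ large. Then $\Phi(E)$ is a
quantum curve localized along $\{P=0\}$, and $P(X)=0$ on smooth elements. If $S$ is empty and $P$
is in general position, $\Phi(E)$ has finite density.
\end{prp}

\begin{prp}\label{prop:3}
Let $x$ be regular for a quantum curve $H$, and set
$$
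   N_x=\{w\in\Q:X_1^*w=\bar xw\}.
$$
Then $u\mapsto u_1f_0$ induces an isomorphism $\Psi(H)_x\to H/N_x^\perp$. These spaces are
finite-dimensional. The eigenvalues of $\theta(x)$, with multiplicities, are given by the
intersection of $\Sigma$ with $\{x\}\times\C$.
\end{prp}

In particular, $\Psi(H)$ is wild if $\Sigma$ is algebraic and all but finitely many points are
regular.

\begin{prp}\label{prop:4}
\begin{enumerate}
\item For $E$ wild there is a natural unitary isomorphism $E\cong\Psi\Phi(E)$, and $\Psi$ does not
vanish on any non-zero summand of $\Phi(E)$.
\item Let $H$ be a quantum curve with algebraic spectrum for which all but finitely many points
are regular. There is a natural unitary isomorphism $H\cong\Phi\Psi(H)\oplus H_0$ with
$\Psi(H_0)=0$. If every point is regular, then $H_0=0$.
\end{enumerate}
\end{prp}

\begin{prp}\label{prop:5}
For $E$ wild, $\Et$ is unitarily isomorphic to $\Psi(\Phi(E)^\sharp)$.
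\end{prp}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $H$ have finite density, and rotate so that $P_H$ is in general position. By Propositions
\ref{prop:1}, \ref{prop:3} and \ref{prop:4}, we have $H\cong\Phi(E)$, where $E$ is defined on all
of $\C$ and has characteristic polynomial $P_H$. By Proposition \ref{prop:2}, $P_H(X)=0$ and $H$ is
localized along $\Sigma$. Both conclusions are invariant under rotation. Propositions \ref{prop:1}
and \ref{prop:3} now give the first statement in the original coordinates.

Conversely, let $H$ be a quantum curve localized along some algebraic curve, and rotate this curve
into general position. Then all points are regular, so $H\cong\Phi\Psi(H)$. By the last assertion of
Proposition \ref{prop:2}, $H$ has finite density. This applies to $\Phi(E)$ for every wild $E$, so
$\Phi$ takes values in $\QC$.

In view of Proposition \ref{prop:4}, the second statement follows if we show that an object $H_0$
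of $\QC$ with $\Psi(H_0)=0$ is a finite sum of vertical lines. Its polynomial depends only on $x$,
so that of $H_0^\sharp$ depends only on $\xi$. Hence $H_0^\sharp\cong\Phi(E)$, where $E$ is defined
on $\C$ and $\theta$ has constant eigenvalues. Then $\theta$ is bounded, so it is parallel and
normal by Lemma \ref{lem:liou}. Thus $E$ is a sum of trivial line bundles with constant $\theta$.
The same argument applied to $L_p$ shows that the Fock transform of the trivial line bundle with
$\theta=-p$ is $L_p^\sharp$. So $H_0$ is a sum of vertical lines.

The third statement is Proposition \ref{prop:5}.
\end{proof}

\section{Proof of the propositions}

We may assume that the given objects are non-zero. We write $\triangle$ for the Laplacian
$\sum\partial_\alpha^2$ of $\C^2=\R^4$. For a polynomial $P$ and $\delta=\dist(z,\{P=0\})$ we will use
\begin{equation}\label{eq:poly}
   |\partial^\beta P(z)|\leq C|P(z)|\,\delta^{-|\beta|}.
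\end{equation}
Indeed, factoring $P$ on the lines through $z$ gives $|P|\leq2^{\deg P}|P(z)|$ on the ball of
radius $\delta$, and Cauchy's inequalities apply.

\subsection{Proposition \ref{prop:1}}

For computations at a point outside $\Sigma$ we translate this point to $0$. Put
$G_s=(B^*B+s)^{-1}$, so that $G_1=(A^*A)^{-1}$. Bijectivity of the Dirac operator means
$AG_1A^*+BG_0B^*=1$. Adding the two diagonal entries, we get the identity of forms
\begin{equation}\label{eq:complete}
    \sum_i\big(X_iG_1X_i^*+X_i^*G_0X_i\big)=2 .
\end{equation}

Fix $z_0\notin\Sigma$ and let $\ell(s)=\log\frac{s}{s+1}$. The function
$$
   \omega(z)=\sum_k\big(\ell(\mu_k(z))-\ell(\mu_k(z_0))\big)
$$
is a regularization of $\log\det B_z^*B_z-\log\det A_z^*A_z$. Put $\rho=2+|z-z_0|$. By
(\ref{eq:lip}), the terms with $\mu_k(z_0)>4\rho^2$ are $O(\rho\,\mu_k(z_0)^{-3/2})$. By finite
density their sum is $O(1)$. Also, $-\ell(\mu_k(z_0))=\lambda_k^{-1}+O(k^{-3/2})$. So the series
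converges locally uniformly outside $\Sigma$, and
\begin{equation}\label{eq:omega}
   \omega(z)=\sum_{\mu_k(z_0)\leq4\rho^2}\ell(\mu_k(z))+\sum_{\lambda_k\leq\rho^2}\lambda_k^{-1}+O(1).
\end{equation}
Since $\ell(s)<\min(0,\log s)$, for large $\rho$ we obtain
\begin{equation}\label{eq:upper}
   \omega(z)\leq\min(0,\log\mu(z))+C\log\rho .
\end{equation}

\begin{lmm}
The function $\omega$ is harmonic outside $\Sigma$.
\end{lmm}
\begin{proof}
Translate the point under consideration to $0$. For small $y\in\R^4$,
$$
  G_s(y)=G_s^{1/2}\Big(1-2\sum y_\alpha G_s^{1/2}T_\alpha G_s^{1/2}+|y|^2G_s\Big)^{-1}G_s^{1/2}.
$$
Here $T_\alpha G_s^{1/2}$ is bounded and $G_s^{1/2}$ is in the third Schatten class. Hence
$G_s(y)-G_s$ is analytic in $y$ for the trace norm, uniformly in $s\in[0,1]$. For two positive
compact operators with trace class difference, the trace of the difference is the sum of the
differences of the ordered eigenvalues. Therefore
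$$
   \omega(y)-\omega(0)=-\int_0^1\Tr(G_s(y)-G_s)\,ds .
$$
The expansion above gives, at $y=0$,
\begin{equation}\label{eq:lapG}
   \triangle G_s=8G_s\Big(\sum T_\alpha G_sT_\alpha-1\Big)G_s .
\end{equation}

Let $v_k$ be an orthonormal eigenbasis of $B^*B$. Put $\nu_k=\mu_k+1$,
$\kappa_k=\mu_k^{-1}-\nu_k^{-1}$ and $m_{jk}=\sum_i|\ip{X_iv_k}{v_j}|^2$. Then
$\sum_\alpha|\ip{T_\alpha v_k}{v_j}|^2=(m_{jk}+m_{kj})/2$. Taking the trace of (\ref{eq:lapG}) and
integrating in $s$ gives
\begin{align*}
 -\frac18\triangle\omega(0)
 &=\frac12\sum_{j,k}m_{jk}\Big(\frac1{\mu_j\mu_k}-\frac1{\nu_j\nu_k}\Big)-\sum_j\kappa_j\\
 &=\frac12\sum_{j,k}m_{jk}\Big(\frac{\kappa_j}{\nu_k}+\frac{\kappa_k}{\mu_j}\Big)-\sum_j\kappa_j .
\end{align*}
Both series have non-negative terms, and $\sum\kappa_j<\infty$. Evaluating (\ref{eq:complete}) on
$v_j$ gives $\sum_k(m_{jk}/\nu_k+m_{kj}/\mu_k)=2$. So the two series cancel.
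\end{proof}

Let $f$ be an entire function with divisor $\Sigma$. By Lemma \ref{lem:div}, $\omega-\log|f|^2$ is
locally bounded, so it is harmonic on all of $\C^2$. By (\ref{eq:upper}), the spherical means of
$\log|f|$ are at most $C\log\rho$. By Jensen's formula, the area of $\Sigma$ in the ball of radius
$\rho$, counted with multiplicities, is $O(\rho^2)$. A divisor with this property is the divisor of
a polynomial $P=P_H$, by Stoll's theorem \cite{sto}. The positive part of the harmonic function
$\omega-\log|P|^2$ has spherical means $O(\log\rho)$. Hence this function is constant:
\begin{equation}\label{eq:det}
    \omega=\log|P|^2+\text{const}.
\end{equation}

Suppose that $H$ is localized along $\Sigma$. On a generic ray we have $\mu(z)\geq c\rho^2$ for
large $\rho$, so the first sum in (\ref{eq:omega}) is bounded. Comparing with (\ref{eq:det}) gives
the formula for $\deg P$.

It remains to prove the regularity statement, for which we may not assume localization. By
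(\ref{eq:poly}), (\ref{eq:upper}) and (\ref{eq:det}),
\begin{equation}\label{eq:weak}
   \mu(z)\geq|z|^{-C}\quad\text{if $|z|$ is large and }\dist(z,\Sigma)\geq1 .
\end{equation}
We improve this bound by a maximum principle.

\begin{lmm}\label{lem:barrier}
Near any $z\notin\Sigma$ there is a smooth function $q\geq\mu$ with $q(z)=\mu(z)$ and the
following property: if $|\nabla q|^2\leq2q$ at $z$, then at this point
$$
    \frac{\triangle q}{q}\leq2\frac{|\nabla q|^2}{q^2}-\frac1{q+1/2}.
$$
\end{lmm}
\begin{proof}
Translate $z$ to $0$ and let $v$ be a unit eigenvector for $\mu=\mu(0)$. Put
$m_\alpha=\ip{T_\alpha v}{v}$ and $w_\alpha=T_\alpha v-m_\alpha v$. Let $q(y)$ be the Rayleigh
quotient of $B_y^*B_y$ on $v+2\sum y_\alpha G_{-\mu/2}w_\alpha$. We expand it to second order,
using $B^*B-\mu\leq B^*B-\mu/2$. This gives
$$
   \nabla q(0)=-2m,\qquad \triangle q(0)\leq8-8\sum\ip{G_{-\mu/2}w_\alpha}{w_\alpha}.
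$$
Set $\tau=1-|m|^2/\mu$; the hypothesis says $\tau\geq\frac12$. Since $G_0\geq G_1$, identity
(\ref{eq:complete}) gives $\sum T_\alpha G_0T_\alpha\geq1$. Hence
$\sum\ip{G_0w_\alpha}{w_\alpha}\geq\tau$. As $\sum\|w_\alpha\|^2\leq\mu+\frac12$, the
Cauchy--Schwarz inequality gives $\sum\|G_0w_\alpha\|^2\geq\tau^2/(\mu+\frac12)$. Finally,
$G_{-\mu/2}\geq G_0+\frac\mu2G_0^2$. Altogether,
$$
   \triangle q(0)\leq\frac{8|m|^2}{\mu}-\frac{4\mu\tau^2}{\mu+1/2},
$$
which implies the claim.
\end{proof}

Let $P$ be in general position, and let $z_1=(x,\xi)$ with $x$ bounded and $|\xi|$ large. For a
small fixed $\varepsilon$, estimate (\ref{eq:weak}) holds on the ball of radius
$\varrho=\varepsilon|\xi|$ about $z_1$. Suppose that $\mu(z_1)\leq1$, and put
$g(z)=\exp(-\varrho^{-3/2}|z-z_1|^2)$. On the boundary of the ball $\mu/g>1$. So $\mu/g$ has an
interior minimum, at which $\mu\leq1$. There the function $q$ of Lemma \ref{lem:barrier} touches a
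multiple of $g$ from above. Hence $|\nabla q|/q\leq2\varrho^{-1/2}$ and
$\triangle q/q\geq-8\varrho^{-3/2}$. The lemma gives
$-8\varrho^{-3/2}\leq8\varrho^{-1}-\frac23$, which is false for large $\varrho$. Thus
$\mu(z_1)>1$, and every point is regular.

\subsection{Proposition \ref{prop:2}}\label{ssec:prop2}

Let $H=\Phi(E)$, and let $t_1,\dots,t_4$ be the real and imaginary parts of $W_1,W_2$. Since $\Pi$
preserves smooth elements, these are dense in $H$ and in $\Q$. By (\ref{eq:second}) the operators
$t_\alpha-T_\alpha$ are bounded on $\Q$. Thus $X$ is a pair, and it has charge $1$ by Lemma
\ref{lem:adhm}.

On compact subsets of $U$, both $A^*A$ and $AA^*+BB^*$ equal $-\partial_x\partial_{\bar x}+a^*a$,
up to terms of order at most one in $\partial_x,\partial_{\bar x},a,a^*$. The usual interior
estimates therefore give the following, for $\psi\in H$.
\begin{equation}\label{eq:local}
\parbox{0.82\textwidth}{On a compact subset of $U$, each derivative of $(a^*a)^k\psi_j$ and of
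$(a^*a)^kG\psi_j$ is bounded by a constant times $\|\psi\|$.}
\end{equation}

\paragraph{Maximality.}
Let $M$ be a matrix whose entries are linear in the $t_\alpha-z_\alpha$. Let $h$ have entries in
$H$, and suppose $|\ip{h}{\Pi M\psi}|\leq C_1\|\psi\|$ for all smooth harmonic $\psi$. From
$\Pi M=\Pi M\Pi+\Pi[\Pi,M]$ we get
\begin{equation}\label{eq:max}
    M^*h\in L^2,\qquad\|M^*h\|\leq C_1+C\|h\|,
\end{equation}
with $C$ independent of $z$. In particular, $h\in\Q$ as soon as the two functionals
$\psi\mapsto\ip{X_j\psi}{h}$ are bounded. This implies maximality.

\paragraph{Compactness.}
Take a bounded subset of $\Q$. Its elements $\psi$ have uniformly small $L^2$ norm where $|x|$ or
$a^*a$ is large. So it suffices to treat $\alpha=\chi\ip{\psi}{f_n}$, where $n$ is fixed and $\chi$
is a cut-off function supported in a disk $\Omega\subset\C$. For the rest of this paragraph we use
the operators of Subsection \ref{ssec:nahm} at a fixed $\xi\in\widehat U$. The equations of $\psi$
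show that $g=A^*\alpha$ and $g'=B^*\alpha$ are bounded in $L^2(\Omega)$. We have
$\alpha=\Pi\alpha+AGg+BGg'$, where $\Pi$ has finite rank. Moreover $\|AGg\|^2=\ip{Gg}{g}$, likewise
for $g'$, and $G$ is compact as a map to $L^2(\Omega)$. So the $\alpha$ form a relatively compact set.

\paragraph{The Dirac operator.}
The range of $D_z$ is closed, by compactness. Suppose that $D_z$ is not bijective. We claim that
there is a unit vector $\psi\in\Q$ with $\|(t_\alpha-z_\alpha)\psi\|\leq C$ for all $\alpha$, where
$C$ does not depend on $z$. This is clear if $B_z$ has a kernel. If $(h_1,h_2)$ is orthogonal to the
range, apply (\ref{eq:max}) to the Dirac operator $M$ of $W-z$. The claim follows because
$MM^*$ equals $\sum(t_\alpha-z_\alpha)^2$ up to a constant matrix.

Now let $z=(p,\xi)$, where the closed disk $\Omega$ of radius $\rho$ about $p$ lies in $U$. The norm
of $\psi$ outside $\Omega$ is at most $2C/\rho$. By (\ref{eq:local}), its norm on $\Omega$ is at most
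$(2C+C_\Omega)/|\xi|$. This is impossible if first $\rho$ and then $|\xi|$ are chosen large. Hence
$H$ is a quantum curve.

\paragraph{The polynomial relation.}
Let $M$ be $\prod(x-p)^N$ times the adjugate matrix of $\theta-a^*$. It commutes with $Z_1$ and
$Z_2$, and $Z_2M=P(W)$. For smooth $\psi\in H$ we have $Z_1\psi_2=Z_2\psi_1$, so
$A(M\psi_2)=P(W)\psi$. Since $\theta$ grows polynomially and $N$ is large, $M\psi_2$ is in $L^2$,
and it remains so after division by $\prod(x-p)$. Cutting off near $S$ and infinity shows that it is in
the domain of $Z$. So $P(W)\psi$ is exact, and $P(X)\psi=\Pi P(W)\psi=0$.

\paragraph{Localization.}
Let $v$ be a unit eigenvector for $\mu=\mu(z)$. Let $\|\cdot\|_k$ be the Sobolev norm defined by the
words of length at most $k$ in the $t_\alpha-z_\alpha$. The operator $c_\alpha=[[t_\alpha,\Pi],\Pi]$
is bounded for all these norms, uniformly in $z$. The operator $t_\alpha-c_\alpha$ commutes with
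$\Pi$ and restricts to $T_\alpha$. Therefore
$$
   \sum(t_\alpha-z_\alpha-c_\alpha)^2v=\big(\mu+\tfrac12\big)v
$$
holds weakly in $L^2(U,E\otimes F)^2$. The estimates for the harmonic oscillator give
$\|v\|_{k+2}\leq C_k(\|v\|_{k+1}+(1+\mu)\|v\|_k)$. So $v$ is smooth, and
$\|v\|_k\leq C_k(1+\mu)^{k/2}$ uniformly in $z$. Since $\|(X_j-z_j)^*v\|\leq\mu^{1/2}$, for a
multi-index with $|\beta|=k\geq1$ we get
$$
   \|(X^*-\bar z)^\beta v\|^2\leq C\mu^{1/2}\|v\|_{2k-1}\leq C\mu^{1/2}(1+\mu)^{k-1/2}.
$$
Expand $P(X)^*v=0$ about $z$ and use (\ref{eq:poly}), with $\delta=\dist(z,\{P=0\})>0$:
$$
   1\leq C\Big(\frac{\mu}{1+\mu}\Big)^{1/4}\ \sum_{k=1}^{\deg P}\Big(\frac{1+\mu}{\delta^2}\Big)^{k/2}.
$$
This gives $1+\mu\geq c\delta^2$. It also gives a positive lower bound for $\mu$ when $\delta$ is
bounded below. So $H$ is localized.

\paragraph{Finite density.}
Suppose that $S$ is empty and $P$ is in general position. Then $|\theta|\leq C(1+|x|)$, and the
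curvature of $E$ is $O(|x|^{-2})$. Rescale the disk of radius $|x_0|/2$ about a distant point $x_0$
to unit size. The curvature stays bounded, so the interior estimate for the holomorphic section
$\theta$ shows that $\nabla\theta$ is bounded on $\C$. Hence all the $[Z_i^*,Z_j]$ are bounded.
Expanding $\|A^*\psi\|^2+\|B^*\psi\|^2=0$, with a cut-off at infinity, we obtain
$\|A\psi_j\|\leq C\|\psi\|$ for all $\psi\in H$.

Let $\widetilde\nabla$ be the unitary connection with $\widetilde\nabla_{\bar x}=Z_1$. On the span
of the eigenvectors of $R$ with $\lambda_k\leq t$, where $t\geq1$, we then have
$$
   \|\widetilde\nabla\psi\|^2+\|(\theta-a^*)\psi\|^2+t^{-1}\|x\psi\|^2\leq C_1\|\psi\|^2 .
$$
We bound the dimension of this span by Neumann bracketing on unit squares. The squares on which
$|x|^2>C_1t$ contribute nothing, which leaves $O(t)$ squares. On each of them choose a radial gauge.
The connection form is uniformly bounded, and $\theta$ is within $O(1)$ of a constant diagonal
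matrix. We remove this matrix by conjugating with operators $V_\xi$. The left side is then at least
$\frac12(\|d\psi\|^2+\|a^*\psi\|^2)-C\|\psi\|^2$, a fixed form with discrete spectrum. So each square
contributes $O(1)$, and $H$ has finite density.

\subsection{Proposition \ref{prop:3}}

We use (\ref{eq:barg}) and put $B(\zeta)=-B_{(x,\bar\zeta)}$, so that
$$
    B(\zeta)m=\big((X_2^*-\zeta)m,\ (\bar x-X_1^*)m\big).
$$
As $x$ is regular, $B(\zeta)$ is uniformly bounded below for large $\zeta$. In particular, only
finitely many points $(x,\bar\zeta)$ lie in $\Sigma$. For $w\in N_x$, the constant function
$k_w=(w,0)$ is a coclosed element of $K'^2$. We claim that $w\mapsto\Pi'k_w$ is a bijection from
$N_x$ to $\Psi(H)_x$.

Suppose that $k_w=B'm$. Then $m(\zeta)$ is entire and bounded, hence constant. The equation
$(X_2^*-\zeta)m=w$ gives $m=0$ and $w=0$.

Conversely, let $k$ be coclosed. Then $k(\zeta)$ is orthogonal to $A_{(x,\bar\zeta)}\Q$. So outside
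$\Sigma$ we have $k(\zeta)=B(\zeta)m(\zeta)$ for a unique $m(\zeta)\in\Q$. If $\Lambda$ is a bounded
left inverse of one $B(\zeta_1)$, then $\Lambda B(\zeta)-1$ is compact on $\Q$. By the analytic
Fredholm theorem, $m=(\Lambda B)^{-1}\Lambda k$ is meromorphic. Its poles lie in $\Sigma$. Let $m_-$
be the sum of its principal parts, and $m_+=m-m_-$.

The function $Bm_-=k-Bm_+$ is entire and bounded, so it equals its limit at infinity. This limit
has the form $(w,0)$. Thus
$$
   (X_1^*-\bar x)m_-=0,\qquad m_-=-w\zeta^{-1}-X_2^*w\,\zeta^{-2}-\cdots .
$$
So $w$ and $X_2^*w$ are in $N_x$. For large $\zeta$ we have
$\|m_+(\zeta)\|\leq C(1+\|k(\zeta)\|)$. By (\ref{eq:dom}), $m_+\in\Q'$. Hence $k=k_w+B'm_+$, which
proves the claim.

For harmonic $u$ we have $\ip{u}{k_w}=\ip{u_1f_0}{w}$, which gives the isomorphism of the
proposition. The argument also identifies $N_x$ with the direct sum, over the points
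$(x,\bar\zeta_0)\in\Sigma$, of the spaces of principal parts $m$ at $\zeta_0$ for which $Bm$ is
holomorphic. In the notation of the proof of Lemma \ref{lem:div}, $Bm$ is bounded exactly when
$\varpi Bm$ is. By the Smith normal form of $b$, the dimension of the space at $\zeta_0$ is
therefore the order of $\det b$ along the line. This is the intersection multiplicity.

On this space $m=(X_2^*-\zeta)^{-1}w$ has its only pole at $\zeta_0$, so $\zeta_0$ is the only
eigenvalue of $X_2^*$. Finally, $k_wa-k_{X_2^*w}=-B'w$ is coexact. So $X_2^*$ corresponds to
$\theta(x)^*$, and the statement on eigenvalues follows.

\subsection{Proposition \ref{prop:4}}

Both parts rest on a symmetry of equations (\ref{eq:S0})--(\ref{eq:S2}). Let $E$ be any harmonic
bundle and $H$ any quantum curve. A family of Hilbert--Schmidt maps $m(x):H\to E_x\otimes F$
corresponds to a family of maps $m^\dagger(x):E_x\to K'$ by
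$$
    \ip{(m^\dagger e)v}{h}=\ip{e\otimes v}{mh}.
$$
On $m$ we have the operations $Z_j$ and $\delta_j$, the latter formed with $\Wt=X$. On
$m^\dagger$ we have $Z_j'$ and $\delta_j'$, the latter formed with
$\Wt'=(\nabla_{\bar x},\theta)$. The definitions give, weakly on $\Q$,
\begin{align*}
 (\delta_jm)^\dagger&=-Z_j'^*m^\dagger, & (Z_jm)^\dagger&=\delta_j'^*m^\dagger,\\
 (\delta_j^*m)^\dagger&=-Z_j'm^\dagger, & (Z_j^*m)^\dagger&=\delta_j'm^\dagger .
\end{align*}
Substituting, we find that $(\iota,\phi)$ satisfies (\ref{eq:S0})--(\ref{eq:S2}) if and only if
\begin{equation}\label{eq:dual}
     \iota_j'=(\phi^j)^\dagger,\qquad\phi_j'=(\iota^j)^\dagger
\end{equation}
satisfies the primed equations. Here (\ref{eq:S0}) and (\ref{eq:S2}) are exchanged, and so are the
two halves of (\ref{eq:S1}).

\paragraph{First part.}
Let $H=\Phi(E)$, and enlarge $S$ so that all points of $U$ are regular. By (\ref{eq:local}), the
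maps $\iota_j(x)$ and $\phi_j(x)$ are Hilbert--Schmidt and smooth in $x$, even after composition
with powers of $a^*a$. Define $\iota',\phi'$ by (\ref{eq:dual}). By the primed (\ref{eq:S0}),
$\iota'$ maps $E$ to $\Psi(H)$. By the primed (\ref{eq:S1}), maximality and (\ref{eq:dom}), the
$\phi_j'$ take values in $\Q'$. The same equations then say that $\delta_j'\iota'$ is exact and
$\delta_j'^*\iota'$ is coexact. Applying $\Pi'$, we see that $\iota'$ is a morphism of harmonic
bundles.

Its kernel $E_0$ is a summand of $E$. For all $\psi\in H$ the $E_0$-components of the $G\psi_j$
vanish, so $\Phi(E_0)=0$. Suppose $E_0\neq0$, and let $s$ be a section of $E_0$ as in Theorem
\ref{thm:moc}. Then $(0,e^{-|x|^2/2}s\otimes f_0)$ is closed, hence exact. So $s\otimes f_0$ is
almost everywhere in the image of $\theta-a^*$. But the bounded map
$e\otimes f_n\mapsto\theta(x)^ne/\sqrt{n!}$ kills this image and sends $s\otimes f_0$ to $s$. This
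contradiction shows that $\iota'$ is injective.

By Proposition \ref{prop:3}, surjectivity will follow from $\dim N_p\leq r$ for $p\in U$. Let
$w\in N_p$ and $g=Gw_2$. By (\ref{eq:second}), $(\bar x-\bar p)w=Bg$. Hence $g(p)$ lies in the
kernel of $\theta(p)^*-a$. This kernel has dimension at most $r$, since its elements are
determined by their $f_0$-component. If $g(p)=0$, then $\tilde g=g/(\bar x-\bar p)$ is bounded
near $p$. So $B\tilde g=w$ holds across $p$ in the sense of distributions. Then $B^*B\tilde g=0$,
so $\tilde g$ is smooth near $p$ and belongs to the domain of $Z$. Thus $w$ is both harmonic and
coexact, and $w=0$. This proves the bound.

The unitary part of $\iota'$ is the required isomorphism. If $\Psi$ vanishes on a summand $H_2$ of
$H$, then the $H_2$-component of $\iota'$ is zero. By (\ref{eq:dual}), $G\psi_j=0$ for all
$\psi\in H_2$, so $H_2=0$.

\paragraph{Second part.}
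Let $E=\Psi(H)$, defined on the set $U=\C\setminus S$ of regular points. Lemma \ref{lem:adhm}
provides $\iota',\phi'$, and we define $\iota,\phi$ by (\ref{eq:dual}). Put
$Jh=(\iota_1h,\iota_2h)$. By (\ref{eq:S0}), it solves the equations of a harmonic element on $U$.
Since $\iota'$ is an isometry on each fiber, $|\phi_jh(x)|^2\leq r\|h\|^2$.

\begin{lmm}
We have $\|Jh\|_{L^2}^2\leq\pi\|h\|^2$. If $S$ is empty, $J$ is injective.
\end{lmm}
\begin{proof}
For $z=(x,\xi)\in U\times\C$, let $G(z)$ and $\Pi(z)$ be the operators of the pair
$(Z_1',Z_2'+\xi)$. This pair is conjugate to $Z'$ by $u\mapsto uV_\xi$. Put
$k=\ip{\cdot}{f_0}h$ and $\gamma(z)=\ip{G(z)k}{k}\geq0$. The computation leading to
(\ref{eq:lapG}), together with the formula for $\Pi$, gives
$$
   \triangle G(z)=-4G(z)\big(\Pi_{11}(z)+\Pi_{22}(z)\big)G(z).
$$
Writing $\Pi(z)$ in an orthonormal basis of $E_x$, we obtain
$$
    -\triangle\gamma=4|\ev_\xi Jh(x)|^2 .
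$$
The integral of the right side is $4\pi\|Jh\|^2$. Being non-negative and superharmonic, $\gamma$
extends superharmonically across the polar set $S\times\C$. By the Riesz decomposition it
dominates the convolution of $4|\ev_\xi Jh|^2$ with $1/(4\pi^2|z|^2)$. Fatou's lemma gives
\begin{equation}\label{eq:fatou}
    \|Jh\|^2\leq\pi\liminf_{z\to\infty}|z|^2\gamma(z).
\end{equation}

Fix $x\in U$ and let $\xi\to+\infty$ along the real axis. Let $\tau$ be the real part of $Z_2'$.
For $l,w\in\Q'$ we have
$$
  \xi\ip{l}{w}=\ip{l}{(\tau+\xi)w}-\ip{\tau l}{w},\qquad\|(\tau+\xi)w\|\leq\|G(z)^{-1/2}w\| .
$$
Hence $\xi\|G(z)^{1/2}l\|\leq\|l\|+\|G(z)^{1/2}\tau l\|$. The norm of $G(z)$ does not depend on
$\xi$, so this inequality first shows that $G(z)^{1/2}\to0$ strongly. It then shows that
$\limsup\xi^2\gamma\leq\|h\|^2$ for $h\in\Q$. By (\ref{eq:fatou}) and density, the bound follows.

If $S$ is empty and $Jh=0$, then $\gamma$ is a non-negative harmonic function on $\R^4$, hence
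constant. It tends to $0$ along a ray, so $\gamma=0$ and $h=0$.
\end{proof}

Thus $J$ maps $H$ to $\Phi(E)$. For $h\in\Q$, equations (\ref{eq:S1}) read
\begin{equation}\label{eq:inter}
   JX_jh-W_jJh=A\phi_jh,\qquad JX_j^*h-W_j^*Jh=-B\phi^jh
\end{equation}
on $U$. We must check that $\phi_jh$ lies in the domain of $Z$. Applying $A^*$ to the first
equation gives $A^*A\phi_jh=(Jh)_j$. So $w=\phi_jh-G(Jh)_j$ solves $A^*Aw=0$ on $U$. For a real
test function $\chi$ on $U$, Lemma \ref{lem:gap} and integration by parts give
$$
    c\|\chi w\|^2\leq\|A(\chi w)\|^2=\|(\partial_{\bar x}\chi)w\|^2 .
$$
Now $|w|$ is at most a constant plus a function in $H^1(\C)$. By Hardy's inequality,
$|w|/(\rho\log\rho)$ is square-integrable near $p\in S$, where $\rho=|x-p|$. Using cut-off
functions of $\log\log(1/\rho)$ near $S$, we may therefore take
$\chi=\exp(-\varepsilon\sqrt{1+|x|^2})$. For small $\varepsilon$ this forces $w=0$.

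It now follows from (\ref{eq:inter}) that $J$ is a morphism. By polar decomposition,
$H\cong H_0\oplus H_1$ and $\Phi(E)\cong H_1\oplus H_2$, where $H_0=\ker J$. By (\ref{eq:dual}),
the injective map $\phi'=G'\iota'$ vanishes on $\Psi(H_0)$, so $\Psi(H_0)=0$. Hence $\Psi(H_1)$ has
the same rank as $E$. By the first part so does $\Psi\Phi(E)$. Therefore $\Psi(H_2)=0$, and the
first part gives $H_2=0$. The maps $\iota'$ and $J$ are natural by construction, and so are their
unitary parts.

\subsection{Proposition \ref{prop:5}}

Let $H=\Phi(E)$. It is localized, so all but finitely many $\xi$ lie in $\widehat U$ and are regular
for $H^\sharp$. We only consider such $\xi$. The fiber $\Psi(H^\sharp)_\xi$ is the harmonic space of
$$
    Z'u=\big((\xi-X_2)u,\ ua^*+X_1u\big).
$$
We will construct an isomorphism of Higgs bundles $\Theta:\Psi(H^\sharp)\to\Et$ whose inverse is
bounded uniformly in $\xi$. By Lemma \ref{lem:liou} it is then an isomorphism of harmonic bundles,
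and we may take its unitary part.

\paragraph{The map.}
The operator $\ev_\xi$ intertwines $Z$ with the pair $Z^0=(\nabla_{\bar x}+x/2,\theta-\xi)$ on
$L^2(U,E)$. Multiplication by $s_0=e^{-|x|^2/2}$ intertwines the pair of Subsection \ref{ssec:nahm}
with $Z^0$. Let $\chi$ vanish on a large disk and equal $1$ near infinity. If $\beta$ is closed
for $Z^0$, then $\chi(\theta-\xi)^{-1}\beta_2$ is in the domain of $Z^0$, and
$$
   \tilde\beta=\beta-A^0\big(\chi(\theta-\xi)^{-1}\beta_2\big)
   =(1-\chi)\beta-\big((\partial_{\bar x}\chi)(\theta-\xi)^{-1}\beta_2,\ 0\big)
$$
has bounded support. Let $\kappa\beta\in\Et_\xi$ be the harmonic part of $s_0^{-1}\tilde\beta$. If
$\beta=A^0g$, then $\tilde\beta=A^0((1-\chi)g)$. It follows that $\kappa\beta=0$ if and only if
$\beta$ is exact, and that $\kappa(s_0\alpha)=\alpha$ for $\alpha\in\Et_\xi$.

Put $\Lambda=\kappa\circ\ev_\xi$. It is defined on the closed elements of $Z$, and it vanishes on
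the exact ones. On $\Q$ it satisfies
\begin{equation}\label{eq:Lambda}
    \Lambda X_1=-\widehat\theta\Lambda,\qquad\Lambda X_2=\xi\Lambda .
\end{equation}
By (\ref{eq:max}), the adjoint of $\Lambda|_H$ therefore takes values in $\Q$.

For $u$ closed for $Z'$, define $\Theta u=\Lambda(u_1f_0)$. By (\ref{eq:Lambda}), $\Theta$ vanishes
on exact elements. Closedness implies that $u_1f_1+X_1u_1f_0=(\xi-X_2)u_2f_0$ weakly on $\Q$.
Applying $\Lambda$, we get $\Theta(ua^*)=\widehat\theta\,\Theta u$ for harmonic $u$. So $\Theta$
respects the Higgs fields. Next, we have
$\partial_{\bar\xi}\circ\ev_\xi=\ev_\xi\circ(\partial_{\bar\xi}-\xi/2)$, and the map
$\beta\mapsto\tilde\beta$ is holomorphic in $\xi$. On both sides the $\bar\partial$-operator
preserves exact families. So $\Theta$ is holomorphic.

\paragraph{Injectivity.}
Let $\psi\in H$ satisfy $\Lambda\psi=0$, so that $\ev_\xi\psi=A^0g$. Then $\psi-A(g\otimes e_\xi)$
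is closed and takes values in $E\otimes e_\xi^\perp$. The operator $a^*-\xi$ is bounded below and has
image $e_\xi^\perp$. Hence
$$
   \psi-A(g\otimes e_\xi)=(a^*-\xi)\psi'
$$
with $\psi'\in L^2$. As $a^*-\xi$ is injective even on formal series $\sum c_nf_n$, the element
$\psi'$ is closed. Let $w\in\Q$ satisfy $X_2^*w=\bar\xi w$. By (\ref{eq:second}),
$(a-\bar\xi)w$ is coexact, so $\ip{\psi}{w}=\ip{\psi'}{(a-\bar\xi)w}=0$. Proposition \ref{prop:3},
applied to $H^\sharp$, now shows that $\Theta$ is injective on $\Psi(H^\sharp)_\xi$.

\paragraph{A bounded inverse.}
Define a linear map $s$ from the span of the $f_n$ to functions of $x$ by
$s(f_n)=(-x)^ns_0/\sqrt{n!}$. Then
$$
   (\partial_{\bar x}+x/2)s(v)=0,\qquad s(a^*v)=-xs(v),\qquad\sum_n|s(f_n)|^2=1 .
$$
Given $\alpha\in\Et_\xi$, we use the operators of the Fock transform to put
\begin{gather*}
   \eta(v)=BG\big(\alpha_1s(v)\otimes e_\xi\big),\\
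   c_1(v)=\alpha s(v)\otimes e_\xi-(a^*-\xi)\eta(v),\qquad c_2(v)=x\eta(v)+\eta(a^*v).
\end{gather*}
All these elements are smooth. Since $\alpha$ is closed,
$$
   B^*(\alpha s(v)\otimes e_\xi)=(a^*-\xi)\,\alpha_1s(v)\otimes e_\xi=(a^*-\xi)B^*\eta(v).
$$
Thus $c_1(v)$ is closed, and so is $c_2(v)$. Moreover,
$$
   c_1(a^*v)+xc_1(v)=(\xi-a^*)c_2(v).
$$
Set $u_iv=\Pi c_i(v)$. Projecting the last identity gives $Z_2'u_1=Z_1'u_2$.

As $\Pi\eta=0$, we have $\Pi W_j\eta=[\Pi,W_j]\eta$. Hence $\|u_if_n\|\leq C\|\alpha s(f_n)\|$, with
$C$ independent of $\xi$ and $n$. Summing the squares over $n$ shows that $u$ is Hilbert--Schmidt,
with $\|u\|\leq C\|\alpha\|$. So $u$ is a closed element of $K'^2$. Finally,
$$
   \Theta u=\Lambda c_1(f_0)=\kappa(s_0\alpha)=\alpha .
$$
The harmonic part of $u$ is therefore a preimage of $\alpha$ of norm at most $C\|\alpha\|$. This
completes the proof.

\begin{thebibliography}{99}

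\bibitem{ahk} J. Arnlind, J. Hoppe, M. Kontsevich, \emph{Quantum minimal surfaces},
arXiv:1903.10792.

\bibitem{bd} D. Berenstein, E. Dzienkowski, \emph{Matrix embeddings on flat $\R^3$ and the geometry
of membranes}, Phys. Rev. D 86 (2012).

\bibitem{bk} G. Bhattacharya, M. Kontsevich, \emph{A generalization of King's equation via
noncommutative geometry}, arXiv:2003.03171.

\bibitem{bb} O. Biquard, Ph. Boalch, \emph{Wild non-abelian Hodge theory on curves},
Compos. Math. 140 (2004).

\bibitem{bvb} P. Braam, P. van Baal, \emph{Nahm's transformation for instantons},
Comm. Math. Phys. 122 (1989).

\bibitem{cdhm} P. Clarkson, A. Dzhamay, A. Hone, B. Mitchell, \emph{Special solutions of a discrete
Painlev\'e equation for quantum minimal surfaces}, arXiv:2503.14436.

\bibitem{ct} L. Cornalba, W. Taylor, \emph{Holomorphic curves from matrices}, arXiv:hep-th/9807060.

\bibitem{cg} E. Corrigan, P. Goddard, \emph{Construction of instanton and monopole solutions and
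reciprocity}, Ann. Physics 154 (1984).

\bibitem{fh} G. Felder, J. Hoppe, \emph{Orthogonal polynomials with complex densities and quantum
minimal surfaces}, SIGMA 21 (2025), 103.

\bibitem{hen} P. Henrici, \emph{Bounds for iterates, inverses, spectral variation and fields of
values of non-normal matrices}, Numer. Math. 4 (1962).

\bibitem{hit} N. Hitchin, \emph{The self-duality equations on a Riemann surface},
Proc. London Math. Soc. 55 (1987).

\bibitem{hop} J. Hoppe, \emph{Quantum states from minimal surfaces}, arXiv:2502.18422.

\bibitem{moc} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules},
Ast\'erisque 340 (2011).

\bibitem{moc2} T. Mochizuki, \emph{Good wild harmonic bundles and good filtered Higgs bundles},
SIGMA 17 (2021).

\bibitem{ns} N. Nekrasov, A. Schwarz, \emph{Instantons on noncommutative $\R^4$, and $(2,0)$
superconformal six dimensional theory}, Comm. Math. Phys. 198 (1998).

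\bibitem{qui} D. Quillen, \emph{Determinants of Cauchy--Riemann operators over a Riemann surface},
Funct. Anal. Appl. 19 (1985).

\bibitem{sab} C. Sabbah, \emph{Fourier--Laplace transform of irreducible regular differential
systems on the Riemann sphere}, arXiv:math/0408294.

\bibitem{sto} W. Stoll, \emph{The growth of the area of a transcendental analytic set I, II},
Math. Ann. 156 (1964).

\bibitem{sz1} Sz. Szab\'o, \emph{Nahm transform for integrable connections on the Riemann sphere},
arXiv:math/0511471.

\bibitem{sz2} Sz. Szab\'o, \emph{Nahm transform and parabolic minimal Laplace transform},
arXiv:0704.2744.

\bibitem{sz3} Sz. Szab\'o, \emph{The Plancherel theorem for Fourier--Laplace--Nahm transform for
connections on the projective line}, arXiv:1407.2440.

\bibitem{sz4} Sz. Szab\'o, \emph{Nahm transformation for parabolic integrable connections on the
projective line -- case of generic regular graded residues}, arXiv:1702.03306.

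\end{thebibliography}

\end{document}
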